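\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Var}{\operatorname{Var}}
\begin{document}

\title{Quasilinear SPDEs in divergence form beyond trace class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\partial_tu-\nabla\cdot A(\nabla u)=\xi$ on the $d$-dimensional torus, for a noise which is white in time and has spatial covariance $(1-\Delta)^{-s/2}$. Otto and Weber solved this equation in H\"older spaces for $s>d$. We show that the nonlinear theory ends at this exponent: for $-2<s\le d$, every limit of regularised solutions solves a linear stochastic heat equation, however the uniformly elliptic nonlinearity is adjusted to the regularisation. At the critical exponent $s=d$ we determine the limiting diffusivity. It is obtained by running an explicit quasilinear parabolic system, started from $A$, for a time proportional to the logarithm of the cut-off. No smallness, differentiability or gradient structure is assumed.
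\end{abstract}

\maketitle

\section{Introduction}
This article concerns the equation
\begin{align}\label{eq}
\partial_tu-\nabla\cdot A(\nabla u)=\xi
\end{align}
for a scalar function $u$ on $U=(0,1)\times\T$, where $\T=\R^d/\Z^d$ and $d\ge1$. The map $A$ belongs to the class $\cE_\lambda$ of strongly monotone Lipschitz maps, see \eqref{ell}. The Gaussian noise $\xi$ is white in time and has spatial covariance $K=(1-\Delta)^{-s/2}$. If $s>d$, then $K$ is of trace class and \eqref{eq} is solved by monotonicity methods \cite{KR}. For Lipschitz $DA$, Otto and Weber \cite{OW} proved that $\nabla u$ is then H\"older continuous with any exponent below $\min\{\frac{s-d}2,1\}$. We ask what becomes of \eqref{eq} for $s\le d$, a range which contains space-time white noise ($s=0$) in every dimension.

\medskip

The rescaling $u\mapsto r^{-1}u(r^2t,rx)$ preserves the left hand side of \eqref{eq} and, on small scales, multiplies the noise by $r^{(s-d)/2}$. So $s=d$ is critical and $s<d$ is supercritical, and the renormalised theories for quasilinear equations \cite{OW2,GH} do not apply. We regularise the noise in space and study the limit $\eps\downarrow0$ of
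\begin{align}\label{eqe}
\partial_tu_\eps-\nabla\cdot A_\eps(\nabla u_\eps)=\xi_\eps .
\end{align}
The noise keeps its full strength. The nonlinearity may depend on $\eps$ in any way, which allows for every renormalisation that stays within $\cE_\lambda$. We write $\langle\cdot\rangle$ for the expectation and measure convergence in the norms
\begin{align*}
\|u\|_\kappa^2:=\Big\langle\int_0^1\|u(t)\|_{H^\kappa(\T)}^2dt\Big\rangle,\qquad \kappa<1-\frac{d-s}2 .
\end{align*}
These are exactly the exponents for which the solution of the stochastic heat equation has finite norm. The limits will be solutions $u^a$ of
\begin{align}\label{lin}
\partial_tu^a-\nabla\cdot a\nabla u^a=\xi ,
\end{align}
driven by the same noise.

\begin{theorem}\label{T1}
Let $-2<s\le d$ and $\kappa<1-\frac{d-s}2$, and let $\xi_\eps$ be as in \eqref{moll}.
\begin{itemize}
\item[(i)] Let $A_\eps=A_\eps(t,x,q)$ be deterministic $\cE_\lambda$-fields, and let $u_\eps$ solve \eqref{eqe} with arbitrary deterministic data $u_\eps(0)\in L^2(\T)$. Then every sequence $\eps\downarrow0$ has a subsequence along which
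\begin{align*}
\|u_\eps-\langle u_\eps\rangle-u^a\|_\kappa\to0,\qquad u^a(0)=0,
\end{align*}
for a deterministic uniformly elliptic matrix field $a=a(t,x)$.
\item[(ii)] Let $A_\eps\in\cE_\lambda$ be independent of $(t,x)$, and let $u_\eps(0)=u_0\in L^2(\T)$. Then every sequence has a subsequence along which $\|u_\eps-u^a\|_\kappa\to0$, where $u^a(0)=u_0$ and $a$ is a constant elliptic matrix.
\end{itemize}
\end{theorem}

The bound $s\le d$ is sharp. Suppose that $s>d$, that $A\in C^1$, and that the solution of \eqref{eq} solves \eqref{lin} with constant $a$. The law of $u^a$ has full support in $L^2(0,1;H^1)$, so $\nabla\cdot(A(\nabla\psi)-a\nabla\psi)=0$ for all $\psi$. Hence the symmetric part of $DA$ is constant, which forces $A$ to be affine.

\medskip

Although the limit is linear, the matrix $a$ depends on the nonlinearity. At the critical exponent it is given by the following system for $\cA\colon[0,\infty)\times\R^d\to\R^d$:
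\begin{align}\label{flow}
\partial_\tau\cA=\frac12\,\Sigma(D\cA):D^2\cA,\qquad
\Sigma(a):=\fint_{S^{d-1}}\frac{\theta\otimes\theta}{2\,\theta\cdot a\theta}\,d\theta .
\end{align}
Here the scalar operator $\Sigma:D^2$ acts on each component of $\cA$. We call a solution \emph{elliptic} if it is continuous, smooth for $\tau>0$, and $\cA(\tau,\cdot)\in\cE_{\lambda'}$ for some $\lambda'>0$ and all $\tau$. Let $c_d:=|S^{d-1}|/(2\pi)^d$.

\begin{theorem}\label{T2}
For every initial datum in $\cE_\lambda$, the system \eqref{flow} has a unique elliptic solution.

Let $s=d$ and $\kappa<1$, and let $\xi_\eps$ satisfy \eqref{moll} and \eqref{moll2}. Let $A_\eps$ and $u_\eps$ be as in Theorem~\ref{T1}(ii), and let $\cA_\eps$ be the elliptic solution with initial datum $A_\eps$. Then, as $\eps\downarrow0$,
\begin{align}\label{main}
\|u_\eps-u^{a_\eps}\|_\kappa\to0,\qquad\mbox{where}\quad a_\eps:=D\cA_\eps\big(c_d|\log\eps|,0\big)
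\end{align}
and $u^{a_\eps}(0)=u_0$. In particular, suppose that $A_\eps=A$ and that $A_\infty(q)=\lim_{R\to\infty}A(Rq)/R$ exists for all $q$. Then
\begin{align*}
\|u_\eps-u^a\|_\kappa\to0\qquad\mbox{with}\quad a=D\cA_\infty(1,0),
\end{align*}
where $\cA_\infty$ is the elliptic solution with initial datum $A_\infty$.
\end{theorem}

In the last case the limit depends only on $A_\infty$, and not on the regularisation. The system \eqref{flow} is the renormalisation group flow of \eqref{eq}: $\cA(\tau,\cdot)$ is the effective nonlinearity once the highest frequencies, of total trace $\tau$, have been averaged out. For $\cA=DW$ it is the gradient of the equation
\begin{align*}
\partial_\tau W=\frac14\fint_{S^{d-1}}\log(\theta\cdot D^2W\theta)\,d\theta .
\end{align*}
This has the form of the local potential approximation to the Wegner--Houghton equation \cite{WH}, which is thus asymptotically exact here. For $d=1$, the slope $a=\partial_q\cA$ solves the logarithmic diffusion equation $\partial_\tau a=\frac14\partial_q^2\log a$. If $A(q)/q\to a_\pm$ as $q\to\pm\infty$, the limiting diffusivity is the value at $(\tau,q)=(1,0)$ of the solution which starts from a jump between $a_-$ and $a_+$.

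For $s<d$ we characterise $a$ by \eqref{slope} below, but we do not prove convergence of the whole family. We do not treat $s\le-2$.

\medskip

For $s=0$, equation \eqref{eqe} is a continuum relative of the Ginzburg--Landau interface model. For that lattice model the hydrodynamic limit is due to Funaki and Spohn \cite{FS}, and the Gaussian equilibrium fluctuations are due to Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS}. These works use the Gibbs measure. Closest to ours are \cite{CDS,AD}, which view the dynamics as a problem of nonlinear homogenisation. Cardaliaguet, Dirr and Souganidis \cite{CDS} prove a law of large numbers for \eqref{eqe} with a small noise of finite range. Armstrong and Dario \cite{AD} quantify the hydrodynamic limit on the lattice and show that the noise makes the surface tension $C^2$. Theorem~\ref{T1} uses a different mechanism, which needs no microscopic structure. The response of $u_\eps$ to a forcing converges to that of a random monotone operator. For $s\le d$, one can shift $\nabla u$ by a given vector on an arbitrarily small cylinder at bounded Cameron--Martin cost. A measurable function of the noise cannot detect such shifts, and this forces the operator to be linear.

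\medskip

We know of no earlier result on \eqref{eq} at $s=d$. For other critical and supercritical SPDEs, Gaussian limits have been obtained with the help of an explicit invariant measure \cite{CGT,CKM}, or for logarithmically attenuated noise \cite{DGr}. A nonlinear evolution in the logarithm of the scale was found by Dunlap and Gu \cite{DGu} for the two-dimensional heat equation with attenuated multiplicative noise. Scale-by-scale homogenisation was carried out for a linear critical problem in \cite{CMOW,ABK}. Our derivation of \eqref{flow} is in the spirit of these works. It depends on a regularity theory for \eqref{flow}, which is a system with coefficients depending on the gradient. We find a matrix-valued subsolution of determinant one, which makes the Evans--Krylov argument available.

\section{Setting}
We write $z=(t,x)$ and use the spaces
\begin{align*}
H=L^2(U),\quad \cY=L^2(0,1;H^1(\T)),\quad \cW=\{w\in\cY:\partial_tw\in\cY'\}.
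\end{align*}
Recall that $\cW\subset C([0,1];L^2(\T))$. Norms of functions without a subscript are $L^2$-norms, and spatial frequencies $k$ range over $(2\pi\Z)^d$. The constants in $\lesssim$ do not depend on $\eps$. Our assumptions are as follows.
\begin{itemize}
\item For $\lambda\in(0,1]$, the class $\cE_\lambda$ consists of all $A\colon\R^d\to\R^d$ with
\begin{align}\label{ell}
(A(q)-A(q'))\cdot(q-q')\ge\lambda\max\{|q-q'|^2,|A(q)-A(q')|^2\}.
\end{align}
The ellipticity assumption of \cite{OW} implies \eqref{ell}. An \emph{$\cE_\lambda$-field} is a map $A(z,q)$, measurable in $z$, with $A(z,\cdot)\in\cE_\lambda$ and $A(\cdot,0)\in L^2(U)$. It is \emph{normalised} if $A(\cdot,0)=0$.
\item We have $\xi=K^{1/2}\zeta$, where $\zeta$ is a white noise on $U$, realised on its canonical probability space $\Omega$. The regularisation is by a real and even spatial Fourier multiplier:
\begin{align}\label{moll}
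\xi_\eps=m_\eps\xi,\quad|m_\eps|\le1,\quad m_\eps(k)\to1,\quad\sum_k\hat K_\eps(k)<\infty,
\end{align}
where $\hat K_\eps(k):=m_\eps(k)^2(1+|k|^2)^{-s/2}$. For Theorem~\ref{T2} we also require that $\eps$ is the length of the cut-off:
\begin{align}\label{moll2}
|1-m_\eps(k)|\le C_0\,\eps|k|,\qquad\eps|k|\,|m_\eps(k)|\le C_0 .
\end{align}
This covers the usual even mollifiers and the sharp Fourier cut-off.
\end{itemize}

We use three facts about $F\in L^2(\Omega)$; see \cite{Bog}.
\begin{itemize}
\item[(G1)] By the Cameron--Martin formula, $\langle|F(\zeta+h)|\rangle\le e^{\|h\|^2/2}\langle F^2\rangle^{1/2}$ for $h\in H$.
\item[(G2)] If $F(\zeta+h)=F(\zeta)$ almost surely for each $h\in H$, then $F$ is almost surely constant.
\item[(G3)] If $|F(\zeta+h)-F(\zeta)|\le\|Sh\|$ for all $h\in H$, where $S$ is a bounded operator from $H$ to a Hilbert space, then $\Var F\le\|S\|^2$. If $S$ is compact, the centred $F$ with this property form a precompact subset of $L^2(\Omega)$.
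\end{itemize}
The first part of (G3) is the Gaussian Poincar\'e inequality, and the second follows from it. Indeed, let $\Pi$ be the projection onto the first $n$ vectors of an orthonormal basis of $H$. Conditioning on the corresponding coordinates of $\zeta$ changes $F$ by at most $\|S(1-\Pi)\|$ in $L^2(\Omega)$. It yields a centred $\|S\|$-Lipschitz function on $\R^n$, so that the Arzel\`a--Ascoli theorem applies.

\medskip

As in \cite{OW}, we solve \eqref{eqe} pathwise. Let $v_\eps\in\cY$ solve $(\partial_t-\Delta)v_\eps=\xi_\eps$ with $v_\eps(0)=0$. Then \eqref{eqe} reads
\begin{align*}
\partial_t(u_\eps-v_\eps)=\nabla\cdot(A_\eps(\nabla u_\eps)-\nabla v_\eps).
\end{align*}
This monotone equation has a unique solution $u_\eps-v_\eps\in\cW$, also when a forcing $f\in\cY'$ is added \cite{Lions}. By the energy estimate, the solution is a Lipschitz function of $(v_\eps,f)\in\cY\times\cY'$, with a constant depending only on $\lambda$. Moreover,
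\begin{align}\label{S}
v_\eps(\zeta+h)=v_\eps(\zeta)+m_\eps Sh,\qquad S:=(\partial_t-\Delta)^{-1}K^{1/2}\colon H\to\cY .
\end{align}
On the mode $k$, the operator $S$ is a Volterra operator of norm $\lesssim(1+|k|)^{-1-s/2}$. Hence \emph{$S$ is compact for $s>-2$}.

The solution of \eqref{lin} is defined by duality: for smooth $\varphi$,
\begin{align}\label{dual}
(u^a(t),\varphi)=(u^a(0),\chi(0))+\zeta(K^{1/2}\chi),
\end{align}
where $\chi$ solves $-\partial_t\chi=\nabla\cdot a^T\nabla\chi$ on $(0,t)$ with $\chi(t)=\varphi$, and vanishes at later times.

\medskip

For a normalised field $B$ and $f\in\cY'$, let $w[B,f]\in\cW$ be the solution of
\begin{align*}
\partial_tw-\nabla\cdot B(\nabla w)=f,\qquad w(0)=0 .
\end{align*}
Adding $f$ to the noise in \eqref{eqe} adds $w[B_\eps,f]$ to the solution, where
\begin{align*}
B_\eps(\zeta,z,q):=A_\eps(z,\nabla u_\eps(z)+q)-A_\eps(z,\nabla u_\eps(z)).
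\end{align*}
Fix $\zeta$, a vector $p\in\R^d$ and an interval $I\subset(0,1)$. We call a sequence $w_\eps$, possibly defined only along a subsequence, \emph{admissible} if $w_\eps\rightharpoonup w$ in $L^2(I;H^1)$ and $\partial_tw_\eps-\nabla\cdot B_\eps(p+\nabla w_\eps)$ converges strongly in $L^2(I;H^{-1})$. We say that $B_\eps$ \emph{G-converges} to $B$ if
\begin{align*}
B_\eps(p+\nabla w_\eps)\rightharpoonup B(p+\nabla w)\quad\mbox{in }L^2(I\times\T)
\end{align*}
for all $p$, $I$ and all admissible sequences. By uniqueness for the limit equation, this implies
\begin{align}\label{Gsol}
w[B_\eps,f_\eps]\rightharpoonup w[B,f]\ \mbox{ in }\cW\quad\mbox{whenever }f_\eps\to f\mbox{ in }\cY',
\end{align}
and likewise for any fixed initial datum in $L^2$. Theorem~\ref{T1} rests on two lemmas. The first uses the compactness of $S$, and the second uses $s\le d$.

\begin{lemma}\label{L1}
Let $s>-2$. Every sequence $\eps\downarrow0$ has a deterministic subsequence along which, almost surely, $B_\eps$ G-converges to a normalised $\cE_\lambda$-field $B(\zeta,z,q)$, which is jointly measurable. For each $h\in H$ we have, for almost all $(\zeta,z)$ and all $q$,
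\begin{align}\label{coc}
B(\zeta+h,z,q)=B(\zeta,z,\nabla w(z)+q)-B(\zeta,z,\nabla w(z)),
\end{align}
where $w=w[B(\zeta),K^{1/2}h]$.
\end{lemma}

\begin{lemma}\label{L2}
Let $-2<s\le d$, and let $B$ be a jointly measurable normalised $\cE_\lambda$-field satisfying \eqref{coc}. Then $B(\zeta,z,q)=a(z)q$ for a deterministic matrix field $a$.
\end{lemma}

For $A\in\cE_\lambda$ independent of $z$ we define effective nonlinearities. We regard $U$ as the torus $\R^{1+d}/\Z^{1+d}$. For $N\ge1$ let $\xi_\eps^{\ge N}$ be the part of $\xi_\eps$ with frequencies $|k|\ge N$. Let $\phi^N_p$ be the space-time periodic solution, with vanishing spatial mean, of
\begin{align*}
\partial_t\phi^N_p-\nabla\cdot A(p+\nabla\phi^N_p)=\xi_\eps^{\ge N}.
\end{align*}
This monotone problem is solved pathwise as above, with the same Lipschitz bounds, and $\nabla\phi_p^N\in L^2(U)$ is also Lipschitz in $p$. By uniqueness, $\phi_p^N$ is stationary in space and time. We set
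\begin{align*}
V^N(p):=\Big\langle\int_UA(p+\nabla\phi^N_p)\Big\rangle,\qquad V:=V^1 .
\end{align*}
Testing the equation for $\phi^N_p-\phi^N_{p'}$ with its solution and using Jensen's inequality shows that $V^N\in\cE_\lambda$. With $V^\infty:=A$, the Lipschitz dependence on the solution of the heat equation gives
\begin{align}\label{Vdiff}
\|V^N-V^{N'}\|_\infty^2\lesssim\sum_{N\le|k|<N'}\hat K_\eps(k),\qquad1\le N\le N'\le\infty .
\end{align}
Theorem~\ref{T2} requires a deterministic lemma on \eqref{flow}, and a lemma which compares \eqref{flow} with $V$.

\begin{lemma}\label{L3}
For every $A\in\cE_\lambda$ there is an elliptic solution of \eqref{flow} with $\cA(0,\cdot)=A$ and $\lambda'=\lambda'(d,\lambda)$. Every elliptic solution satisfies
\begin{align}\label{reg}
|\cA(\tau,\cdot)-\cA(0,\cdot)|\le C\sqrt\tau,\qquad|\partial_\tau^iD^j\cA|\le C\tau^{\frac{1-2i-j}2}\quad(i+j\ge1),
\end{align}
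with $C=C(d,\lambda',i,j)$.
\end{lemma}

\begin{lemma}\label{L4}
Let $s=d$ and assume \eqref{moll2}. Let $A\in\cE_\lambda$, $1\le L\le|\log\eps|$ and $N=e^L$. Then every elliptic solution $\cA$ of \eqref{flow} satisfies
\begin{align*}
\|V-\cA(c_dL,\cdot)\|_\infty\le C(d,\lambda,\lambda',C_0)\big(L^{2/5}+\|V^N-\cA(0,\cdot)\|_\infty\big).
\end{align*}
\end{lemma}

The error $L^{2/5}$ is small compared with the natural size $L^{1/2}$ of the gradient. For $L=|\log\eps|$ it is still too large to determine the slope of $V$ on bounded sets. Using the lemma on all intermediate scales removes this defect.

\begin{corollary}\label{C1}
Let $s=d$ and assume \eqref{moll2}. Let $A\in\cE_\lambda$, and let $\cA$ be the solution from Lemma~\ref{L3} with initial datum $A$. Then for $1\le|p|\le|\log\eps|^{9/20}$,
\begin{align*}
|V(p)-V(0)-D\cA(c_d|\log\eps|,0)\,p|\le C(d,\lambda,C_0)|p|^{8/9}.
\end{align*}
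\end{corollary}

\section{Proof of Theorem~\ref{T1}}
We start with (i). We pass to the subsequence of Lemma~\ref{L1} and let $a$ be given by Lemma~\ref{L2}. Fix $t$ and a smooth $\varphi$, and set $F_\eps=(u_\eps(t)-\langle u_\eps(t)\rangle,\varphi)$. The variables $(v_\eps(t),\varphi)$ converge in $L^2(\Omega)$. By \eqref{S}, (G3) applies to $(u_\eps(t)-v_\eps(t),\varphi)$ with a fixed multiple of $S$. Hence the $F_\eps$ are precompact in $L^2(\Omega)$.

Let $F$ be a limit point and let $h\in H$. We have
\begin{align*}
u_\eps(\zeta+h)-u_\eps(\zeta)=w[B_\eps(\zeta),m_\eps K^{1/2}h],
\end{align*}
so that (G1) and \eqref{Gsol} give, almost surely,
\begin{align*}
F(\zeta+h)-F(\zeta)=(w[a,K^{1/2}h](t),\varphi)=\int_Uh\,K^{1/2}\chi .
\end{align*}
By \eqref{dual}, the centred variable $F-(u^a(t),\varphi)$ is invariant under shifts, and it vanishes by (G2). Thus $F_\eps\to(u^a(t),\varphi)$ in $L^2(\Omega)$.

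\medskip

We now upgrade the topology. Since $\|K^{1/2}h\|_{\cY'}\le\|h\|$, (G3) gives
\begin{align}\label{var}
\Var\hat u_\eps(t,k)\lesssim1 .
\end{align}
So each Fourier mode of $u_\eps-\langle u_\eps\rangle$ converges in $L^2(\Omega\times(0,1))$. For $N\ge2$ let $u_\eps^N$ solve \eqref{eqe} with noise $\xi_\eps^{\ge N}$ and the same initial datum. A shift $h$ changes this noise by at most $N^{-1-s/2}\|h\|$ in $\cY'$. From (G3) and from the Lipschitz dependence on $v_\eps$ we get
\begin{align*}
\Var\hat u^N_\eps(t,k)\lesssim N^{-2-s},\qquad
\langle\|u_\eps-u_\eps^N\|_\cY^2\rangle\lesssim\sum_{|k|<N}\hat K_\eps(k)\lesssim N^{d-s}\log N .
\end{align*}
Together these yield
\begin{align*}
\int_0^1\sum_{N\le|k|<2N}\Var\hat u_\eps(t,k)\,dt\lesssim N^{d-s-2}\log N .
\end{align*}
Since $2\kappa+d-s-2<0$, the high modes are uniformly small in $\|\cdot\|_\kappa$. This proves (i).

\medskip

For (ii), assume first that $u_0=0$. Then $\langle u_\eps\rangle$ is constant in space by translation invariance, and it vanishes because the spatial mean of $u_\eps$ is a Brownian motion. Let $V_\eps$ be the effective nonlinearity $V$ of $A_\eps$. We claim that along the subsequence
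\begin{align}\label{slope}
a(z)p=\lim_{\eps\downarrow0}\big(V_\eps(p)-V_\eps(0)\big)\quad\mbox{for almost all }z,
\end{align}
so that $a$ is constant.

Write $\phi_p=\phi_p^1$ and $e_\eps=\phi_0-u_\eps+\int_\T u_\eps dx$. This function has vanishing spatial mean and solves $\partial_te_\eps=\nabla\cdot B_\eps(\nabla e_\eps)$ for $0<t<1$. The bound \eqref{var} holds for $\phi_0$ as well, and $\langle\phi_0\rangle=0$. Hence $\Theta_\eps:=\int_0^1\|e_\eps\|^2_{H^{-d}}dt$ satisfies $\langle\Theta_\eps\rangle\lesssim1$. The energy inequality gives
\begin{align*}
\frac d{dt}\big(t^{d+1}\|e_\eps\|^2\big)+2\lambda t^{d+1}\|\nabla e_\eps\|^2\le(d+1)t^d\|e_\eps\|^2 .
\end{align*}
We insert the interpolation inequality $\|e\|^2\le\rho\|\nabla e\|^2+C\rho^{-d}\|e\|_{H^{-d}}^2$ with $\rho=\lambda t/(d+1)$ and obtain
\begin{align}\label{cacc}
\int_0^1t^{d+1}\|\nabla e_\eps\|^2dt\lesssim\Theta_\eps .
\end{align}
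Next consider $w_\eps=\phi_p-\phi_0$ and its flux
\begin{align*}
J_\eps:=A_\eps(p+\nabla\phi_p)-A_\eps(\nabla\phi_0)=B_\eps(p+\nabla(e_\eps+w_\eps))-B_\eps(\nabla e_\eps).
\end{align*}
We have $\partial_tw_\eps=\nabla\cdot J_\eps$ and the deterministic bound $\|w_\eps\|_\cW+\|J_\eps\|\lesssim|p|$.

Fix $\zeta$ such that $B_\eps$ G-converges to $a$, and take any subsequence along which $\Theta_\eps(\zeta)$ is bounded. By \eqref{cacc}, after a further extraction, $e_\eps$ and $e_\eps+w_\eps$ are admissible on every interval $(t_1,1)$ with $t_1>0$. So each weak limit point $(w,J)$ of $(w_\eps,J_\eps)$ satisfies $J=a(p+\nabla w)$. It follows that $w$ is the unique periodic solution with vanishing spatial mean of $\partial_tw=\nabla\cdot a(p+\nabla w)$, and that $(w,J)$ is deterministic. As $\Theta_\eps$ is tight, $(w_\eps,J_\eps)$ tested against any fixed function converges in probability, hence in expectation. By stationarity, $\langle w_\eps\rangle=0$ and $\langle J_\eps\rangle=V_\eps(p)-V_\eps(0)$. Thus $w=0$, and \eqref{slope} follows.

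\medskip

For general $u_0$, the difference to the solution with zero datum solves $\partial_te=\nabla\cdot B_\eps(\nabla e)$ with $e(0)=u_0$. It is deterministically bounded in $\cW$. Almost surely it converges weakly in $\cW$, and so strongly in $L^2(0,1;H^\kappa)$, to the solution of $\partial_te=\nabla\cdot a\nabla e$ with datum $u_0$. This proves (ii).

\section{Proof of Theorem~\ref{T2}}
Existence of an elliptic solution is part of Lemma~\ref{L3}. We note that the rescaling
\begin{align*}
\cA^R(\tau,q):=R^{-1}\cA(R^2\tau,Rq)
\end{align*}
preserves \eqref{flow} and the ellipticity class. Also, \eqref{moll2} and \eqref{Vdiff} imply that for $s=d$
\begin{align}\label{top}
\|V^{1/\eps}-A\|_\infty\lesssim1 .
\end{align}

To prove uniqueness, let $\cA$ be an elliptic solution with datum $A$, and let $\tau>0$. Set $L=|\log\eps|$ and $R^2=\tau/(c_dL)$, and let $V$ be the effective nonlinearity of $R^{-1}A(R\,\cdot)$ for the sharp cut-off. Lemma~\ref{L4} for $\cA^R$ and \eqref{top} give
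\begin{align*}
\|R\,V(\cdot/R)-\cA(\tau,\cdot)\|_\infty\lesssim RL^{2/5}\to0\qquad(\eps\downarrow0).
\end{align*}
Since $V$ is determined by $A$, so is $\cA(\tau,\cdot)$.

\medskip

It suffices to prove \eqref{main} along a subsequence of any given sequence. We choose it so that Theorem~\ref{T1}(ii) and \eqref{slope} hold with a matrix $a$, and so that $a_\eps\to a'$. Corollary~\ref{C1} and \eqref{slope} give $|ap-a'p|\le C|p|^{8/9}$ for all $|p|\ge1$. Hence $a=a'$. The Fourier series of $u^a$ shows that $\|u^{a_\eps}-u^a\|_\kappa\to0$, and \eqref{main} follows.

Finally, let $A_\eps=A$ and $R^2=c_d|\log\eps|$, so that $a_\eps=D\cA^R(1,0)$. The initial data of $\cA^R$ converge locally uniformly to $A_\infty$. By \eqref{reg} and uniqueness, $\cA^R\to\cA_\infty$ in $C^\infty_{\rm loc}((0,\infty)\times\R^d)$. Therefore $a_\eps\to D\cA_\infty(1,0)$.

\section{Proof of Lemma~\ref{L1}}
The deterministic part of the proof is the compactness method of Murat and Tartar \cite{Tar}; see \cite{Sv} for monotone parabolic operators. We give the argument because we need one subsequence for almost all $\zeta$, and a measurable limit.

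For $f\in\cY'$ put $w_\eps^f=w[B_\eps,f]$ and $J_\eps^f=B_\eps(\nabla w^f_\eps)$. The map $f\mapsto(w^f_\eps,J^f_\eps)\in\cW\times L^2$ vanishes at $0$ and is Lipschitz, uniformly in $\eps$ and $\zeta$. The field $J_\eps^f$ is the difference of the fluxes in \eqref{eqe} with and without the forcing $f$, so it is a Lipschitz function of $v_\eps$. By \eqref{S} and (G3), the bounded variables $\int_UJ^f_\eps\cdot\varphi$ are precompact in $L^2(\Omega)$ for each $f$ and each $\varphi\in L^2$. We choose a subsequence along which they converge almost surely, for $f$ and $\varphi$ in countable dense sets. Then, on a single event of full probability,
\begin{align*}
J_\eps^f\rightharpoonup J^f\mbox{ in }L^2\quad\mbox{and hence}\quad w_\eps^f\rightharpoonup w^f\mbox{ in }\cW\qquad\mbox{for all }f\in\cY'.
\end{align*}
We fix $\zeta$ in this event.

\medskip

Let $w_\eps$ be admissible, and let $(E,J)$ be a weak limit point of $(E_\eps,J_\eps):=(p+\nabla w_\eps,B_\eps(p+\nabla w_\eps))$. We claim that almost everywhere on $I\times\T$
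\begin{align}\label{mono}
(J-J^f)\cdot(E-\nabla w^f)\ge\lambda\max\{|E-\nabla w^f|^2,|J-J^f|^2\}.
\end{align}
The differences $y_\eps=w_\eps-w^f_\eps$ and $j_\eps=J_\eps-J^f_\eps$ satisfy $\partial_ty_\eps=\nabla\cdot j_\eps+g_\eps$, where $g_\eps$ converges strongly in $L^2(I;H^{-1})$. For $\eta\in C_c^\infty(I\times\T)$ this gives
\begin{align*}
\int\eta\,j_\eps\cdot\nabla y_\eps=\frac12\int\partial_t\eta\,y_\eps^2-\int y_\eps\,j_\eps\cdot\nabla\eta+(g_\eps,\eta y_\eps).
\end{align*}
By the Aubin--Lions lemma $y_\eps$ converges strongly in $L^2$. So the right hand side passes to the limit, and the limits satisfy the same identity. Thus $j_\eps\cdot(p+\nabla y_\eps)$ converges in distributions to the left hand side of \eqref{mono}. Now \eqref{mono} follows from \eqref{ell} and weak lower semicontinuity.

\medskip

We next show that $\{w^f:f\in\cY'\}$ is dense in $\cY$. The map $f\mapsto w^f$ from $\cY'$ to $\cY$ is Lipschitz and monotone, as a weak limit of such maps. Hence $f\mapsto(1-\Delta)^{-1}f+nw^f$ is strongly monotone, and therefore onto, for each $n\ge1$. Given a smooth $\psi$ with $\psi(0)=0$, we thus find $f$ with $f=n(1-\Delta)(\psi-w^f)$. We test $\partial_tw^f=\nabla\cdot J^f+f$ with $w^f-\psi$ and use that $|J^f|\le\lambda^{-1}|\nabla w^f|$ by \eqref{mono}. This gives
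\begin{align*}
n\|w^f-\psi\|_\cY\le\lambda^{-1}\|w^f\|_\cY+\|\partial_t\psi\|_{\cY'},
\end{align*}
and density follows by letting $n\to\infty$.

\medskip

By \eqref{mono}, the map $w^f\mapsto J^f$ extends to a Lipschitz map $\psi\mapsto J[\psi]$ from $\cY$ to $L^2$. By continuity, \eqref{mono} holds between any two pairs $(\nabla\psi,J[\psi])$, and between such a pair and any $(E,J)$ as above. Split $\T$ into $2^d$ congruent cubes. For rational $q$ and each cube, fix $\psi$ with $\nabla\psi=q$ on that cube for all times, and set $B(z,q):=J[\psi](z)$ there. By \eqref{mono}, $B$ extends to a normalised $\cE_\lambda$-field, and $|J-B(\cdot,q)|\le\lambda^{-1}|E-q|$ almost everywhere for all rational $q$. Hence $J=B(E)$, which is the G-convergence.

For measurability, let $(f_i)$ be dense in $\cY'$, and let $i(n)$ be the first index with $\|w^{f_i}-\psi\|_\cY<1/n$. Then $J[\psi]=\lim_nJ^{f_{i(n)}}$ is a measurable $L^2$-valued function of $\zeta$, and so it has a jointly measurable version.

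\medskip

It remains to prove \eqref{coc}. By (G1), almost surely G-convergence holds at both $\zeta$ and $\zeta+h$. Let $w_\eps=w[B_\eps(\zeta),m_\eps K^{1/2}h]$, so that $w_\eps\rightharpoonup w$ by \eqref{Gsol}. For smooth $\psi$ with $\psi(0)=0$, put
\begin{align*}
\psi_\eps=w\big[B_\eps(\zeta+h),\,\partial_t\psi-\nabla\cdot B(\zeta+h,\nabla\psi)\big],
\end{align*}
so that $\psi_\eps\rightharpoonup\psi$. By the definition of $B_\eps$,
\begin{align*}
B_\eps(\zeta+h,\nabla\psi_\eps)=B_\eps(\zeta,\nabla w_\eps+\nabla\psi_\eps)-B_\eps(\zeta,\nabla w_\eps).
\end{align*}
In particular $w_\eps+\psi_\eps$ is admissible for $B_\eps(\zeta)$, and we may pass to the weak limit in all three terms. Choosing $\psi$ with $\nabla\psi=q$ locally gives \eqref{coc}.

\section{Proof of Lemma~\ref{L2}}
Fix $q,q'\in\R^d$. We will show that
\begin{align*}
D(\zeta,z):=|B(\zeta,z,q+q')-B(\zeta,z,q)-B(\zeta,z,q')|
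\end{align*}
vanishes almost everywhere. Applied to rational $q,q'$, this shows that the continuous map $B(\zeta,z,\cdot)$ is linear. Then \eqref{coc} says that $B(\zeta+h)=B(\zeta)$, and $B$ is deterministic by (G2).

\medskip

Let $P_r(z_0)=\{|t-t_0|<r^2,\ |x-x_0|<r\}$. Fix $\psi\in C_c^\infty(P_2(0))$ with $\nabla\psi=q'$ on $P_1(0)$, and a vector field $g\in C_c^\infty(P_2(0))$. Fix $t_1>0$ and let $z_0\in U':=(t_1,1-t_1)\times\T$. For small $r$ we define, with $\hat z=(\frac{t-t_0}{r^2},\frac{x-x_0}r)$,
\begin{align*}
\psi_r(z)=r\psi(\hat z),\quad g_r(z)=g(\hat z),\quad f_r=\partial_t\psi_r-\nabla\cdot g_r,\quad h_r=K^{-1/2}f_r .
\end{align*}
The function $f_r$ is a rescaled bump of height $r^{-1}$, width $r$ and duration $r^2$. Because $s\le d$,
\begin{align}\label{cost}
\|h_r\|^2\le\int_0^1\|f_r(t)\|^2_{H^{d/2}}dt\le C(\psi,g).
\end{align}
Since $h_r$ is supported in a shrinking time interval, $h_r\rightharpoonup0$ in $H$.

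We first argue that $B$ does not detect these shifts. With $F(\zeta,z)=B(\zeta,z,q)$, let
\begin{align*}
E_r(\zeta,z_0):=\fint_{P_r(z_0)}|F(\zeta+h_r,z)-F(\zeta,z)|\,dz .
\end{align*}
We claim that
\begin{align}\label{blind}
\int_{U'}\langle E_r(\cdot,z_0)\rangle\,dz_0\to0\qquad(r\downarrow0).
\end{align}
This follows from $h_r\rightharpoonup0$ and \eqref{cost} if $F$ is replaced by a function which depends on finitely many coordinates of $\zeta$ and is Lipschitz in them, uniformly in $z$. Such functions are dense in $L^2(\Omega\times U)$. The error $G$ of the approximation is controlled uniformly in $r$: by (G1), \eqref{cost} and Fubini's theorem,
\begin{align*}
\int_{U'}\fint_{P_r(z_0)}\langle|G(\zeta+h_r,z)|+|G(\zeta,z)|\rangle\,dz\,dz_0\le C(\psi,g)\int_U\langle|G(\cdot,z)|^2\rangle^{1/2}dz .
\end{align*}
This proves \eqref{blind}.

\medskip

We now compute the effect of the shift. For $w=w[B(\zeta),f_r]$ we have
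\begin{align*}
\partial_t(w-\psi_r)-\nabla\cdot\big(B(\nabla w)-B(\nabla\psi_r)\big)=\nabla\cdot\big(B(\nabla\psi_r)-g_r\big),
\end{align*}
and hence $\lambda\|\nabla w-\nabla\psi_r\|\le\|B(\nabla\psi_r)-g_r\|$. From \eqref{coc} we get
\begin{align*}
D(\zeta,z)\le|F(\zeta+h_r,z)-F(\zeta,z)|+\tfrac2\lambda|\nabla w(z)-q'| .
\end{align*}
We average this over $P_r(z_0)$, where $\nabla\psi_r=q'$. As $B$ is normalised, $B(\nabla\psi_r)-g_r$ is supported in $P_{2r}(z_0)$. So for almost all $(\zeta,z_0)$,
\begin{align*}
\fint_{P_r(z_0)}D\le E_r+C(d,\lambda)\Big(\fint_{P_{2r}(z_0)}|B(\zeta,z,\nabla\psi_r)-g_r|^2dz\Big)^{1/2}.
\end{align*}
Let $r\downarrow0$ along a sequence for which $E_r\to0$ almost everywhere. Almost every $z_0$ is a Lebesgue point, with respect to parabolic cylinders, of $D(\zeta,\cdot)$ and of $B(\zeta,\cdot,p)$ for all rational $p$. Since $B$ is uniformly Lipschitz in $p$, we obtain
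\begin{align*}
D(\zeta,z_0)\le C(d,\lambda)\,\|B(\zeta,z_0,\nabla\psi(\cdot))-g\|_{L^2(P_2(0))}
\end{align*}
for almost all $(\zeta,z_0)$. The constant does not depend on $g$. Letting $g$ run through a countable dense set, and then $t_1\downarrow0$, gives $D=0$.

\section{Proof of Lemma~\ref{L3}}
Let $\cA$ be an elliptic solution on some time interval, and let $a=D\cA$, that is, $a_{ij}=\partial_j\cA_i$. Then \eqref{flow} reads $\cL\cA=0$ for the uniformly parabolic scalar operator
\begin{align*}
\cL=\partial_\tau-\frac14\fint\frac{\partial_\theta^2}{\theta\cdot a\theta}\,d\theta .
\end{align*}
Write $b=\partial_\theta a$. By the symmetry of second derivatives, $\partial_\theta^2\cA=b\theta$ and $D(\theta\cdot a\theta)=b^T\theta$. Differentiating the equation therefore gives
\begin{align}\label{La}
\cL a=-\frac14\fint\frac{b\theta\otimes b^T\theta}{(\theta\cdot a\theta)^2}\,d\theta .
\end{align}

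Let $\sigma$ be the symmetric part of $a$. We define a symmetric $2d\times2d$ matrix $M(a)$ through its quadratic form: for $Z=(p,r)\in\R^{2d}$,
\begin{align*}
M_Z(a):=Z\cdot M(a)Z&=\max_{y\in\R^d}\{2y\cdot(ap+r)-y\cdot ay\}-2p\cdot r\\
&=|\sigma^{1/2}p|^2+|\sigma^{-1/2}((a-\sigma)p+r)|^2 .
\end{align*}
This matrix is known from the variational approach to non-symmetric homogenisation \cite{FP,AKM}. The second formula shows that $\det M(a)=1$, and that $a\mapsto M(a)$ is bi-Lipschitz on compact sets of elliptic matrices. It also shows that an upper bound on $M(a)$ is equivalent to bounds on $|a|$ and $|\sigma^{-1}|$. We claim that
\begin{align}\label{sub}
\cL\,M_Z(a)\le0\qquad\mbox{for every }Z .
\end{align}
Let $y$ be the maximiser and $e=bp-\frac12(b+b^T)y$. Expanding the maximum gives
\begin{align*}
M_Z'(a)c=y\cdot c(2p-y),\qquad M_Z''(a)(b,b)=2\,e\cdot\sigma^{-1}e .
\end{align*}
For $c=b\theta\otimes b^T\theta$ we have $M_Z'(a)c=\alpha\beta$, where $\alpha=\theta\cdot b^Ty$ and $\beta=\theta\cdot b(2p-y)$. Since $\beta-\alpha=2\,\theta\cdot e$,
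\begin{align*}
\alpha\beta\ge-(\theta\cdot e)^2\ge-(\theta\cdot a\theta)\,(e\cdot\sigma^{-1}e).
\end{align*}
The chain rule and \eqref{La} now give \eqref{sub}:
\begin{align*}
\cL\,M_Z(a)=-\frac14\fint\frac1{\theta\cdot a\theta}\Big(2\,e\cdot\sigma^{-1}e+\frac{\alpha\beta}{\theta\cdot a\theta}\Big)d\theta\le0 .
\end{align*}

\medskip

We deduce that $a$ is H\"older continuous by the argument of Evans and Krylov, cf.\ \cite[Section 17.4]{GT}. Let $M,M'$ be two values of $M(a)$. Both have determinant one, so $\operatorname{tr}M^{-1}(M'-M)\ge0$ by the inequality of arithmetic and geometric means. Hence the negative part of $M'-M$ is bounded by a constant times its positive part. For a sufficiently fine finite net of unit vectors $Z_i$, it follows that
\begin{align}\label{net}
|M'-M|\lesssim\max_iZ_i\cdot(M'-M)Z_i .
\end{align}
Let $Q_R$ be a backward parabolic cylinder of size $R$ in $\{\tau>0\}$. Put $h_i=M_{Z_i}(a)$ and $\omega(R)=\sum_i\operatorname{osc}_{Q_R}h_i$. The functions $g_i=\sup_{Q_R}h_i-h_i$ are non-negative supersolutions of $\cL$. The weak Harnack inequality of Krylov and Safonov \cite[Chapter VII]{Lie} states that, for some $\gamma>0$ and a cylinder $Q^-\subset Q_R$ of comparable size preceding $Q_{R/4}$,
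\begin{align*}
\Big(\fint_{Q^-}g_i^\gamma\Big)^{1/\gamma}\lesssim\inf_{Q_{R/4}}g_i .
\end{align*}
The right hand side is at most $\omega(R)-\omega(R/4)$. So there is a point of $Q^-$ at which all $g_i\lesssim\omega(R)-\omega(R/4)$. We apply \eqref{net} with $M$ the value at this point and $M'$ any value on $Q_R$, and find $\omega(R)\lesssim\omega(R)-\omega(R/4)$. Thus $\omega(R/4)\le(1-c)\omega(R)$ with $c=c(d,\lambda')>0$. By \eqref{net}, this is a scale-invariant interior H\"older estimate for $a$.

For suitable $C$, the function $C(|q-q_0|^2+C(\tau-\tau_0))^{1/2}$ is a supersolution of $\cL$ for $\tau>\tau_0$. As $\cA(\tau_0,\cdot)$ is Lipschitz, comparison gives
\begin{align*}
|\cA(\tau,q_0)-\cA(\tau_0,q_0)|\lesssim\sqrt{\tau-\tau_0}.
\end{align*}
This contains the first bound in \eqref{reg}, and it shows that $\operatorname{osc}_{Q_R}\cA\lesssim R$. We apply the interior Schauder estimates \cite[Chapter IV]{Lie} to the components of $\cL\cA=0$ on cylinders of size $\sqrt\tau/2$. Each application gains one derivative on $\cA$, and hence on the coefficients of $\cL$. This proves \eqref{reg}.

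\medskip

We turn to existence. Suppose first that $A\in\cE_\lambda$ has bounded derivatives of all positive orders. The system \eqref{flow} is diagonal, and its coefficients depend only on first derivatives. So Schauder theory and the contraction principle give a solution with $\cA-A$ bounded, on a time interval which depends only on the ellipticity and on $\|DA\|_{C^2}$. By \eqref{sub} and the maximum principle, the bound $M(D\cA)\le C(d,\lambda)$ persists. Thus $\cA(\tau,\cdot)\in\cE_{\lambda'}$ with $\lambda'=\lambda'(d,\lambda)$ as long as the solution exists, and by \eqref{reg} it can be continued for all times. For general $A$ we mollify, which preserves the convex class $\cE_\lambda$, and pass to the limit using \eqref{reg}.

\section{Proof of Lemma~\ref{L4}}
After translating $A$ and $\cA$ in $q$, it suffices to show
\begin{align}\label{goal}
|V(0)-\cA(c_dL,0)|\lesssim E:=L^{2/5}+\|V^N-\cA(0,\cdot)\|_\infty .
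\end{align}
By \eqref{Vdiff} and \eqref{reg}, we may assume that $L$ is large. We will construct an approximation of $\phi^1_0$ scale by scale. All fields are periodic in space and time. We write $O(\rho)$ for a random field of norm $\lesssim\rho$ in $L^2(\Omega\times U)$, and $\mu=|\omega|^{1/2}+|k|$ for the parabolic size of a space-time frequency $(\omega,k)$. Set
\begin{align*}
n=\lceil L^{1/4}\rceil,\quad\delta=\frac{c_dL}n,\quad\tau_j=(n-j)\delta,\quad N_j=e^{jL/n},\quad\Gamma=e^{\sqrt L}.
\end{align*}
We split $\xi_\eps^{\ge1}=\xi^1+\dots+\xi^n+\xi^*$ into independent parts. For $j<n$, the part $\xi^j$ has the frequencies in $I_j=\{\Gamma^2N_{j-1}\le|k|<N_j\}$, and $\xi^n=\xi_\eps^{\ge N}$. The remaining frequencies have trace $\lesssim n\sqrt L+\delta\lesssim L^{3/4}$. Hence $v^*=(\partial_t-\Delta)^{-1}\xi^*$ satisfies
\begin{align}\label{rest}
\nabla v^*=O(L^{3/8}).
\end{align}

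\medskip

We begin with the building blocks $(\phi_j(q),F_j(q))$, indexed by $q\in\R^d$. For $j<n$, let $a=D\cA(\tau_{j-1},q)$ and define
\begin{align*}
\phi_j(q)=(\partial_t-\nabla\cdot a\nabla)^{-1}\xi^j,\qquad F_j(q)=a\nabla\phi_j(q).
\end{align*}
For $j=n$, let $\Pi$ be the Fourier projection onto $\{\mu\ge N\}$ and define
\begin{align*}
\phi_n(q)=\Pi\phi_q^N,\qquad F_n(q)=\Pi A(q+\nabla\phi_q^N).
\end{align*}
For every $j$ these fields are stationary, centred and determined by $\xi^j$. Their spectrum lies in $\{\mu\ge\Gamma^2N_{j-1}\}$, and
\begin{gather}
\partial_t\phi_j(q)=\nabla\cdot F_j(q)+\xi^j,\label{b1}\\
\big\langle|\nabla\phi_j(q)-\nabla\phi_j(q')|^2+|F_j(q)-F_j(q')|^2\big\rangle\lesssim|q-q'|^2 .\label{b2}
\end{gather}
The bound \eqref{b2} is the energy estimate. For $j<n$ it uses $\langle|\nabla\phi_j|^2\rangle\lesssim\delta$, see \eqref{cov} below, and $|D^2\cA(\tau_{j-1},\cdot)|\lesssim\delta^{-1/2}$.

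The projection $\Pi$ removes little. A shift $h$ changes $\nabla(\partial_t-\Delta)^{-1}\xi^n$ by at most $N^{-1-d/2}\|h\|$ in $L^2$. By (G3), each space-time Fourier coefficient of the centred fields $\nabla\phi_q^N$ and $A(q+\nabla\phi_q^N)-V^N(q)$ has variance $\lesssim N^{-2-d}$. There are $\lesssim N^{2+d}$ frequencies with $\mu<N$. Hence, uniformly in $q$,
\begin{align}\label{b3}
A(q+\nabla\phi_n(q))=V^N(q)+F_n(q)+O(1).
\end{align}

For $j<n$ the field $\phi_j(q)$ is Gaussian, has finitely many spatial modes, and is continuous in $(q,z)$. With $\nu=k\cdot ak$, the mode $k$ has temporal covariance
\begin{align*}
\hat K_\eps(k)\,\frac{\cosh\nu(\frac12-|t|)}{2\nu\sinh\frac\nu2},\qquad|t|\le1,
\end{align*}
and the last fraction is $\frac12$-Lipschitz in $t$. Let $\varrho(z,z')=|t-t'|^{1/2}+|x-x'|$. Using \eqref{moll2} and comparing sums with integrals, we obtain
\begin{gather}
\langle\nabla\phi_j(q)\otimes\nabla\phi_j(q)\rangle=\sum_{k\in I_j}\hat K_\eps(k)\frac{k\otimes k}{2\nu}\coth\frac\nu2=\delta\,\Sigma(a)+O(\sqrt L),\label{cov}\\
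\langle|\nabla\phi_j(q)(z)-\nabla\phi_j(q)(z')|^2\rangle\lesssim\delta N_j^2\varrho(z,z')^2 .\label{inc}
\end{gather}
The error in \eqref{cov} is uniform in $q$ and comes from the omitted frequencies $N_{j-1}\le|k|<\Gamma^2N_{j-1}$; all other errors are bounded.

\medskip

We now define the candidate for the gradient, going from large to small scales. Let $X_0=0$ and
\begin{align*}
X_j(z)=X_{j-1}(z)+G_j(z),\qquad G_j(z)=\nabla\phi_j(Y_j(z))(z).
\end{align*}
Here $Y_j=X_{j-1}$ for $j<n$, and $Y_n$ is $X_{n-1}$ rounded to $\Z^d$. The rounding ensures that $G_n$ is defined almost everywhere. We write $F_j(Y_j)$ for the field $z\mapsto F_j(Y_j(z))(z)$. The field $Y_j$ depends only on $\xi^1,\dots,\xi^{j-1}$. Conditionally on these, $F_j(Y_j)$ is centred, and for $j<n$ the vector $G_j(z)$ is a centred Gaussian whose covariance $C_j$ is given by \eqref{cov}. In particular $\langle|X_j|^2\rangle\lesssim L$ for $j<n$.

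We claim that
\begin{align}\label{flux}
A(X_n)=\cA(\tau_0,0)+\sum_{j=1}^nF_j(Y_j)+O(E).
\end{align}
For $j<n$ we expand around $(\tau_{j-1},X_{j-1})$, and we use \eqref{flow} to replace the time derivative:
\begin{align*}
\cA(\tau_j,X_j)-\cA(\tau_{j-1},X_{j-1})=F_j(Y_j)&+\tfrac12(G_j\otimes G_j-C_j):D^2\cA\\
&+\tfrac12(C_j-\delta\Sigma(D\cA)):D^2\cA+T_j .
\end{align*}
By \eqref{reg}, the remainder satisfies
\begin{align*}
|T_j|\lesssim\tau_j^{-1}(|G_j|^3+\delta|G_j|)+\tau_j^{-3/2}\delta^2=O\Big(\frac{\sqrt\delta}{n-j}\Big).
\end{align*}
The second terms of the expansion are martingale differences in $j$ of size $O(\sqrt{\delta/(n-j)})$, so their sum is $O(\sqrt{\delta\log n})$. By \eqref{cov}, the third terms sum to $O(\sqrt L\sum_{j<n}\tau_j^{-1/2})=O(n)$. Since $\sqrt\delta\log n+n\lesssim L^{2/5}$, we arrive at
\begin{align*}
\cA(\delta,X_{n-1})=\cA(\tau_0,0)+\sum_{j<n}F_j(Y_j)+O(L^{2/5}).
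\end{align*}
By \eqref{reg}, the left hand side is $V^N(X_{n-1})+O(E)$. By \eqref{b3}, stationarity and independence, $A(X_n)=V^N(X_{n-1})+F_n(Y_n)+O(1)$. This proves \eqref{flux}.

\medskip

The fields $G_j$ are not gradients, because $Y_j$ depends on $z$. We next construct $y_j$ and $\Phi_j$ with
\begin{align}\label{glue}
\partial_ty_j=\nabla\cdot\Phi_j+\xi^j,\qquad\nabla y_j=G_j+O(1),\qquad\Phi_j=F_j(Y_j)+O(1).
\end{align}
Fix $j$ and set $\ell=(\Gamma N_{j-1})^{-1}$. By \eqref{b2}, \eqref{inc} and independence, we have for $i<n$
\begin{align*}
\langle|X_i(z)-X_i(z')|^2\rangle\le C\langle|X_{i-1}(z)-X_{i-1}(z')|^2\rangle+CLN_i^2\varrho(z,z')^2 .
\end{align*}
We iterate this. Since $C^nL\ll\Gamma^2$ for large $L$, we find that $X_{j-1}$ varies slowly on the scale $\ell$:
\begin{align}\label{slow}
\langle|X_{j-1}(z)-X_{j-1}(z')|^2\rangle\le\ell^{-2}\varrho(z,z')^2 .
\end{align}
Fix a non-negative Schwartz function on $\R^{1+d}$ with integral one and with Fourier transform supported in $\{\mu\le1\}$. Let $\eta$ be its parabolic rescaling to the scale $\ell$, and define
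\begin{align*}
(\tilde y,\tilde\Phi)(z)=\int_{\R^{1+d}}\eta(z-z')\,\big(\phi_j(X_{j-1}(z')),F_j(X_{j-1}(z'))\big)(z)\,dz' .
\end{align*}
Put $w(q)=\phi_j(q)-\phi_j(0)$ and $J(q)=F_j(q)-F_j(0)$. We use \eqref{b1} and the fact that derivatives of $\eta$ have integral zero. Omitting the arguments of the integrands, we get
\begin{align*}
\nabla\tilde y&=\int\eta\,\nabla\phi_j+\int w\,\nabla\eta,\\
\partial_t\tilde y&=\nabla\cdot\tilde\Phi+\xi^j+R,\qquad R=\int(w\,\partial_t\eta-J\cdot\nabla\eta).
\end{align*}
By Jensen's inequality, independence, \eqref{b2} and \eqref{slow}, we have $\int\eta\nabla\phi_j=G_j+O(1)$ and $\tilde\Phi=F_j(Y_j)+O(1)$.

For the remaining terms, note that $\partial_tw(q)=\nabla\cdot J(q)$. Distinguishing the cases $|k|^2\ge|\omega|$ and $|k|^2<|\omega|$, we see that $\mu|\hat w|\lesssim|\widehat{\nabla w}|+|\hat J|$. The spectrum lies in $\{\mu\ge\Gamma/\ell\}$, so \eqref{b2} gives
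\begin{align*}
\langle|w(q)|^2\rangle\lesssim(\ell/\Gamma)^2|q|^2,\qquad\langle|J(q)|^2\rangle\lesssim|q|^2 .
\end{align*}
With $\langle|X_{j-1}|^2\rangle\lesssim L$, we obtain $\int w\nabla\eta=O(\sqrt L/\Gamma)$ and $R=O(\sqrt L/\ell)$. By the choice of $\eta$, the spectrum of $R$ lies in $\{\mu\ge(\Gamma-1)/\ell\}$. Hence $r=(\partial_t-\Delta)^{-1}R$ satisfies $\nabla r=O(\sqrt L/\Gamma)$. Thus \eqref{glue} holds for $y_j=\tilde y-r$ and $\Phi_j=\tilde\Phi-\nabla r$.

\medskip

Finally, let $y=\sum_jy_j+v^*$ and $\Phi=\cA(\tau_0,0)+\sum_j\Phi_j+\nabla v^*$. From \eqref{rest}, \eqref{flux} and \eqref{glue} we get
\begin{align*}
\partial_ty=\nabla\cdot\Phi+\xi_\eps^{\ge1},\qquad\nabla y=X_n+O(E),\qquad\Phi=A(\nabla y)+O(E).
\end{align*}
Testing the equation for $y-\phi_0^1$ with its solution gives
\begin{align*}
\int_U(\Phi-A(\nabla\phi^1_0))\cdot\nabla(y-\phi_0^1)=0,
\end{align*}
and therefore $\lambda\|\nabla y-\nabla\phi_0^1\|\le\|\Phi-A(\nabla y)\|$. It follows that $A(\nabla\phi_0^1)=A(X_n)+O(E)$. We insert \eqref{flux} and average over $\Omega\times U$. The $F_j(Y_j)$ are centred and $\tau_0=c_dL$, so we obtain \eqref{goal}.

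\section{Proof of Corollary~\ref{C1}}
Let $L_i=2^{-i}|\log\eps|$, for those $i\ge0$ with $L_i\ge1$. Put $W_0=\cA(c_dL_0,\cdot)$. For $i\ge1$, let $W_i$ be the value at time $c_dL_i$ of the solution from Lemma~\ref{L3} with initial datum $V^{\exp L_i}\in\cE_\lambda$. Lemma~\ref{L4}, \eqref{top} and \eqref{reg} give
\begin{align*}
\|V-W_i\|_\infty\lesssim L_i^{2/5},\qquad\|D^2W_i\|_\infty\lesssim L_i^{-1/2}.
\end{align*}
We apply the inequality $\|Dg\|_\infty^2\lesssim\|g\|_\infty\|D^2g\|_\infty$ to $g=W_i-W_{i-1}$ and find $\|DW_i-DW_{i-1}\|_\infty\lesssim L_i^{-1/20}$. Summing the geometric series gives $\|DW_i-DW_0\|_\infty\lesssim L_i^{-1/20}$. Taylor's formula for $W_i$ now yields
\begin{align*}
|V(p)-V(0)-DW_0(0)p|\lesssim L_i^{2/5}+|p|^2L_i^{-1/2}+|p|L_i^{-1/20}.
\end{align*}
For $1\le|p|\le|\log\eps|^{9/20}$ we can choose $i$ with $|p|^{20/9}\le L_i<2|p|^{20/9}$. Each of the three terms is then $\lesssim|p|^{8/9}$.

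\begin{thebibliography}{99}
\bibitem{ABK} S.~Armstrong, A.~Bou-Rabee and T.~Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
\bibitem{AD} S.~Armstrong and P.~Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. arXiv:2203.14926.
\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.
\bibitem{Bog} V.~I.~Bogachev. \emph{Gaussian measures}. American Mathematical Society, 1998.
\bibitem{CGT} G.~Cannizzaro, M.~Gubinelli and F.~Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. arXiv:2304.05730.
\bibitem{CKM} G.~Cannizzaro, T.~Klose and Q.~Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945.
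\bibitem{CDS} P.~Cardaliaguet, N.~Dirr and P.~E.~Souganidis. Scaling limits and stochastic homogenization for some nonlinear parabolic equations. arXiv:2004.03857.
\bibitem{CMOW} G.~Chatzigeorgiou, P.~Morfe, F.~Otto and L.~Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244.
\bibitem{DGr} A.~Dunlap and C.~Graham. Edwards--Wilkinson fluctuations in subcritical 2D stochastic heat equations. arXiv:2405.09520.
\bibitem{DGu} A.~Dunlap and Y.~Gu. A forward-backward SDE from the 2D nonlinear stochastic heat equation. \emph{Ann. Probab.} 50 (2022).
\bibitem{FP} A.~Fannjiang and G.~Papanicolaou. Convection enhanced diffusion for periodic flows. \emph{SIAM J. Appl. Math.} 54 (1994).
\bibitem{FS} T.~Funaki and H.~Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185 (1997).
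\bibitem{GH} M.~Gerencs\'er and M.~Hairer. A solution theory for quasilinear singular SPDEs. \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29 (2001).
\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger. \emph{Elliptic partial differential equations of second order}. Second edition, Springer, 1983.
\bibitem{KR} N.~V.~Krylov and B.~L.~Rozovskii. Stochastic evolution equations. \emph{J. Soviet Math.} 16 (1981).
\bibitem{Lie} G.~M.~Lieberman. \emph{Second order parabolic differential equations}. World Scientific, 1996.
\bibitem{Lions} J.-L.~Lions. \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}. Dunod, 1969.
\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183 (1997).
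\bibitem{OW} F.~Otto and H.~Weber. Quasi-linear SPDEs in divergence form. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 7 (2019).
\bibitem{OW2} F.~Otto and H.~Weber. Quasilinear SPDEs via rough paths. \emph{Arch. Ration. Mech. Anal.} 232 (2019).
\bibitem{Sv} N.~Svanstedt. G-convergence of parabolic operators. \emph{Nonlinear Anal.} 36 (1999).
\bibitem{Tar} L.~Tartar. \emph{The general theory of homogenization}. Springer, 2009.
\bibitem{WH} F.~J.~Wegner and A.~Houghton. Renormalization group equation for critical phenomena. \emph{Phys. Rev. A} 8 (1973).
\end{thebibliography}

\end{document}
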